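\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\g}{\mathfrak}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Polar actions on symmetric spaces of noncompact type]{A splitting theorem for polar actions on symmetric spaces of noncompact type, and the classification of homogeneous polar foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every polar action on a symmetric space of noncompact type is orbit equivalent to the canonical extension of a product of a hyperpolar action, a trivial action, and polar actions on rank one spaces. We then classify homogeneous polar foliations in every rank and codimension, and determine all sections of polar actions.
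\end{abstract}

\maketitle

\section{Introduction}

Let $M=G/K$ be a symmetric space of noncompact type, where $G$ is the identity component of the isometry group. We allow $M$ to be reducible, with any symmetric metric. A closed connected subgroup $H\subset G$ acts \emph{polarly} if some complete connected totally geodesic submanifold $\Sigma$, a \emph{section}, meets all orbits and is orthogonal to them. The action is \emph{hyperpolar} if $\Sigma$ is flat. If all orbits of a polar action have the same dimension, they form a \emph{homogeneous polar foliation}.

\subsection*{Previous results}
Nontrivial polar actions on irreducible compact symmetric spaces of higher rank are hyperpolar (Kollross and Lytchak \cite{KL}). Polar foliations of simply connected compact symmetric spaces split into trivial, hyperpolar and rank one factors (Lytchak \cite{Ly}, completed by Wiesendorf \cite{Wi}). Both statements fail in noncompact type \cite[Proposition 4.2]{BDT}, although duality applies to reductive algebraic groups \cite{Ko}.

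In noncompact type, polar actions have been classified on $\R H^n$ by Wu \cite{Wu}, on $\mathbb CH^n$ by D\'iaz-Ramos, Dom\'inguez-V\'azquez and Kollross \cite{DDK}, and in cohomogeneity one, where the last step is due to Sanmart\'in-L\'opez and Solonenko \cite{SS}. Homogeneous polar foliations have been classified:
\begin{itemize}
\item in the hyperpolar case, by Berndt, D\'iaz-Ramos and Tamaru \cite{BDT};
\item on $\mathbb CH^n$, by Berndt and D\'iaz-Ramos \cite{BD};
\item in codimension two on irreducible spaces \cite{DL1}, and in 2026 on all rank one spaces \cite{DL2}, by D\'iaz-Ramos and Lorenzo-Naveiro.
\end{itemize}
The general higher rank case remained open. As noted in \cite{DL2}, the main difficulty was that no restriction on the sections was known beyond their being totally geodesic.

\subsection*{New results}
Fix $o\in M$, with Cartan decomposition $\g g=\g k\oplus\g p$ and involution $\theta$. Fix a maximal abelian subspace $\g a\subset\g p$ and a set $\Lambda$ of simple restricted roots. Let $A_\lambda\in\g a$ be the metric dual of a root $\lambda$. For $\Theta\subset\Lambda$ we use the following notation:
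\begin{itemize}
\item $\g a_\Theta=\bigcap_{\alpha\in\Theta}\ker\alpha$, and $\g z_\Theta$ is its centralizer in $\g g$;
\item $\g g^\Theta$ is the sum of the noncompact simple ideals of $\g z_\Theta$;
\item $\g n_\Theta$ is the sum of the positive root spaces not contained in $\g z_\Theta$, and $\g n=\g n_\emptyset$.
\end{itemize}
Thus $\g z_\Theta\oplus\g n_\Theta$ is parabolic. Let $Z_\Theta$ and $N_\Theta$ be the corresponding connected groups. The totally geodesic submanifold $F_\Theta=Z_\Theta\cdot o$ is the product of a Euclidean space and the \emph{boundary component} $B_\Theta$, the symmetric space of $\g g^\Theta$. The map $N_\Theta\times F_\Theta\to M$ is a diffeomorphism. For $H'\subset Z_\Theta$, the orbits of $H'N_\Theta$ are the sets $N_\Theta\cdot(H'\cdot y)$ with $y\in F_\Theta$. Slightly extending the terminology of \cite{BT}, we call this action the \emph{canonical extension} of the action of $H'$ on $F_\Theta$.

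\begin{main}\label{A}
Let $H$ act polarly on $M$ with section $\Sigma$; singular orbits are allowed. For suitable $o\in\Sigma$, $\g a$, $\Lambda$ and $\Theta$ we have $H\subset Z_\Theta N_\Theta$, and there are a Riemannian splitting $F_\Theta=M_0\times\dots\times M_k$ and closed connected groups $H_i\subset Z_\Theta$, with $H_i$ acting on $M_i$ only, such that:
\begin{enumerate}
\item $H$ has the same orbits as $H_0H_1\cdots H_kN_\Theta$;
\item $\Sigma=\Sigma_0\times\dots\times\Sigma_k$, and $H_i$ acts polarly on $M_i$ with section $\Sigma_i$;
\item $H_0$ acts hyperpolarly on $M_0$;
\item for $i\geq1$, either $H_i$ is trivial, or $M_i$ has rank one and $\Sigma_i$ is a real hyperbolic space.
\end{enumerate}
Conversely, the canonical extension of a polar action on $F_\Theta$ is polar.
\end{main}

In particular, suppose that $M$ is irreducible of higher rank and that the action is neither trivial nor hyperpolar. Then $H$ lies in a proper parabolic subgroup whose unipotent radical preserves every $H$-orbit.

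An \emph{admissible datum} $(\Psi,\Phi,\g w,V)$ consists of:
\begin{itemize}
\item disjoint sets $\Psi,\Phi\subset\Lambda$ such that each $\alpha\in\Phi$ is orthogonal to all other roots in $\Psi\cup\Phi$;
\item a subspace $\g w=\bigoplus_{\alpha\in\Phi}\g w_\alpha$, where $0\neq\g w_\alpha\subset\g g_\alpha$ and $[\g w_\alpha,\g w_\alpha]=0$;
\item a subspace $V\subset\g a_\Psi$ such that each $A_\alpha$, $\alpha\in\Phi$, lies in $V$ or is orthogonal to $V$.
\end{itemize}

\begin{main}\label{B}
For every admissible datum, the connected group with Lie algebra
\[
V\oplus(\g n_\Psi\ominus\g w)
\]
acts freely and polarly on $M$. Every homogeneous polar foliation of $M$ is congruent to the orbit foliation of one of these groups.
\end{main}

\begin{main}\label{C}
A complete connected totally geodesic submanifold of $M$ is a section of some polar action if and only if it is congruent to one with tangent space
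\[
(\g g^\Psi\cap\g p)\oplus(\g a_\Psi\ominus V)\oplus(1-\theta)\g w
\]
for an admissible datum. One may take $V\subset\g a_{\Psi\cup\Phi}$. The section is then isometric to $B_\Psi\times\mathbb E^d\times\prod_{\alpha\in\Phi}\R H^{1+\dim\g w_\alpha}$, where the factor belonging to $\alpha$ has curvature $-|\alpha|^2$.
\end{main}

Theorem \ref{A} reduces the classification of polar actions to the hyperpolar and rank one cases. We do not classify the actions with singular orbits in those two cases. Nor do we determine when two data in Theorem \ref{B} give congruent foliations.

\subsection*{Method}
We build on the approach of \cite{BD}. Polarity says that the subalgebra $\g h$ is orthogonal to the algebra generated by the section \cite{Go,BDT}. In \cite{BD} this is tested on brackets of elements of $\g h$, to show that the components of $\g h$ outside a model subalgebra normalize the model and do not affect the orbits. There the required grading comes from a Borel subalgebra containing $\g h$. Here we obtain a grading from the section itself, by a symplectic dimension count. A trace inequality then replaces the explicit rank one computations. The proofs use no classification of totally geodesic submanifolds or of polar actions.

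\section{Preliminaries}

Let $B$ be the invariant symmetric form on $\g g$ that extends the metric on $\g p$. On each simple ideal it is a positive multiple of the Killing form. Put $\langle X,Y\rangle=-B(X,\theta Y)$. The symbol $\perp$ and the word \emph{isotropic} refer to $B$. Complements $\ominus$ and projections $\pr$ refer to $\langle\,,\rangle$. For $\theta$-stable subspaces the two notions of orthogonality agree.

We have $(\ad X)^t=-\ad\theta X$, $\g g_0=\g k_0\oplus\g a$, and $[\theta U,U]=|U|^2A_\lambda$ for $U\in\g g_\lambda$. A subspace $\g e$ is \emph{graded} if $[\g a,\g e]\subset\g e$, and then $\g e_\lambda=\g e\cap\g g_\lambda$. For a root $\lambda$ put
\[
\g z_\lambda=Z_{\g g}(\ker\lambda),\qquad \g v_\lambda=\g z_\lambda^\perp=\bigoplus_{\mu\notin\R\lambda}\g g_\mu .
\]
Let $\g g^\lambda$ be the unique noncompact simple ideal of $\g z_\lambda$. It has real rank one and is generated by the root spaces in $\g z_\lambda$.

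We use three standard facts.
\begin{itemize}
\item[(J)] If $A\in\g p$ and $T\in\g k$ commute, then $\ad A$ is a real polynomial in the normal operator $\ad(A+T)$.
\item[(S)] A trilinear map that is symmetric in one pair of arguments and skew in another pair vanishes.
\item[(M)] Every solvable subalgebra of a real semisimple Lie algebra lies in $\g t\oplus\g a_\Theta\oplus\g n_\Theta$, for a suitable Cartan decomposition, suitable $\g a,\Lambda,\Theta$, and an abelian $\g t\subset\g k\cap\g z_\Theta$ (Mostow \cite{Mo2}; see \cite[\S2.3]{DL1}). In particular, in rank one a connected solvable group fixes a point of $M$ or of $M(\infty)$.
\end{itemize}

The next lemma is a form of the classical description of transitive groups.

\begin{lemma}\label{transitive}
Let $\g z\subset\g g$ be a $\theta$-stable subalgebra, and let $\g e\subset\g z$ be a subalgebra with $\g e+(\g z\cap\g k)=\g z$. There are a maximal abelian subspace $\g c\subset\g z\cap\g p$ and a positive system for $(\g z,\g c)$ such that:
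\begin{enumerate}
\item for each $A\in\g c$ there is $T\in\g z\cap\g k$ centralizing $\g c$ with $A+T\in\g e$;
\item $\g e$ is the sum of $\g e\cap Z_{\g z}(\g c)$ and some full root spaces, including all positive ones.
\end{enumerate}
\end{lemma}

\begin{proof}
The connected group of $\g e$ has an open orbit in the totally geodesic submanifold $\exp(\g z\cap\g p)\cdot o$. It acts isometrically, so it is transitive there. By the Levi and Iwasawa decompositions it equals $SK'$, with $S$ connected solvable and $K'$ compact. Since $K'$ has a fixed point in this submanifold, $S$ is transitive too.

Apply (M) to the projection of $\operatorname{Lie}(S)$ to the sum of the noncompact simple ideals of $\g z$. The group in (M) has an orbit of dimension $\dim\g a_\Theta+\dim\g n_\Theta$, so transitivity forces $\Theta=\emptyset$. Hence $\operatorname{Lie}(S)$ lies in a minimal parabolic subalgebra of $\g z$. Any such subalgebra has the form $Z_{\g z\cap\g k}(\g c)\oplus\g c\oplus\g n'$, and $\operatorname{Lie}(S)$ projects onto $\g c\oplus\g n'$. This gives (1).

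By (J), $\g c$ normalizes $\g e$, so $\g n'\subset\g e$. Suppose that $\g e$ contains a nonzero vector of negative root $-\lambda$. Then it contains the corresponding $\g{sl}_2$, whose Weyl element preserves $\g e$ and exchanges the root spaces of $\pm\lambda$. This gives (2).
\end{proof}

For $\g z=\g g$, the lemma gives $\g g^\Theta+\g n_\Theta\subset\g e\subset\g z_\Theta+\g n_\Theta$ for suitable $\g a,\Lambda,\Theta$. If $\g z$ is simple of real rank one, then $\g e$ equals $\g z$ or lies in a minimal parabolic subalgebra.

The trace estimate in the next proof is familiar from doubly stochastic operators; compare \cite{Gu}.

\begin{lemma}\label{expansion}
Let $\sigma\cong\g{sl}_2(\R)$ be a $\theta$-stable subalgebra, and let $W\subset\g g$ be a $\sigma$-submodule without nonzero fixed vectors. If a subspace $E\subset W$ satisfies $\dim[\sigma,E]\leq\dim E$, then $E$ is $\sigma$-invariant.
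\end{lemma}

\begin{proof}
Choose a basis of $\sigma$ acting on $W$ by operators $Z_j=\pm Z_j^t$ such that $C=\sum Z_j^tZ_j$ is the Casimir operator. Then $C$ is positive definite and commutes with $\sigma$. Put $R_j=C^{-1/2}Z_j$ and $F=\sum R_jE$. We have $\sum R_j^tR_j=\sum R_jR_j^t=1$ and $\dim F\leq\dim E$. With Hilbert--Schmidt norms,
\[
\dim E=\sum\|\pr_FR_j\pr_E\|^2\leq\sum\|\pr_FR_j\|^2=\dim F .
\]
So equality holds, and $\pr_FR_j=\pr_FR_j\pr_E$. Transposing gives $R_jF\subset E$. Hence $E$ is invariant under $[R_i,R_j]=C^{-1}[Z_i,Z_j]$, and so under every $C^{-1}Z_j$. It is then invariant under $\sum(C^{-1}Z_j^t)(C^{-1}Z_j)=C^{-1}$, hence under $C$ and every $Z_j$.
\end{proof}

\section{A grading adapted to the section}\label{grading}

Let $H$ act polarly with section $\Sigma$. By Sard's theorem, the regular values of the surjection $H\times\Sigma\to M$ are dense. So we can choose $o\in\Sigma$ such that $\g s=T_o\Sigma$ is the whole normal space of $H\cdot o$. Put
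\[
\g l=[\g s,\g s]\oplus\g s,\qquad \g q=\g l^\perp .
\]
Then $\g g=\g l\oplus\g q$ and $[\g l,\g q]\subset\g q$. Let $L$ be the connected group of $\g l$, so that $\Sigma=L\cdot o$. A Killing field $Y$ is orthogonal to $\Sigma$ along $\Sigma$ if and only if $Y\perp\Ad(L)\g s$, that is, $Y\in\g q$. Therefore
\begin{equation}\label{polar}
\g h\subset\g q,\qquad(1-\theta)\g h=\g q\cap\g p .
\end{equation}
Suppose that $W\subset\g q$ is $\theta$-stable and invariant under an abelian subspace of $\g p$ that has no zero weight on $W$. Then $\dim(W\cap\g p)=\frac12\dim W$, so \eqref{polar} gives
\begin{equation}\label{half}
\dim\pr_W\g h\geq\tfrac12\dim W .
\end{equation}

\begin{lemma}\label{orbits}
If $\hat{\g h}$ is a subalgebra with $\g h\subset\hat{\g h}\subset\g q$, then its connected group has the same orbits as $H$.
\end{lemma}

\begin{proof}
The fields in $\hat{\g h}$ are orthogonal to every section $h\Sigma$, $h\in H$. So they are tangent to the $H$-orbits on a dense set, and annihilate all smooth $H$-invariant functions. These functions separate the orbits, since the action is proper.
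\end{proof}

Fix a maximal abelian subspace $\g b\subset\g s$. Let $\g z$ be its centralizer in $\g g$, and choose $X_0\in\g b$ with centralizer $\g z$. Write $\g q=(\g q\cap\g z)\oplus\g q_*$, where $\g q_*$ is the sum of the nonzero $\g b$-weight spaces of $\g q$. Let $Y\mapsto\bar Y$ be the projection to $\g q_*$. For $X\in\g b$ define, on $\g q_*$,
\[
\omega_X(Y,Y')=B([X,Y],Y'),\qquad D_X=(\ad X_0)^{-1}\ad X .
\]
The form $\omega_{X_0}$ is symplectic.

\begin{lemma}\label{lagrangian}
The subspace $\bar{\g h}$ is Lagrangian for $\omega_{X_0}$ and invariant under every $D_X$. Moreover, $(1-\theta)(\g h\cap\g z)=(\g z\cap\g p)\ominus\g b$.
\end{lemma}

\begin{proof}
For $Y,Y'\in\g h$ we have $\omega_X(\bar Y,\bar Y')=B(X,[Y,Y'])=0$. By \eqref{half}, $\bar{\g h}$ is Lagrangian. Since $\omega_X=\omega_{X_0}(D_X\,\cdot\,,\cdot)$, it is $D_X$-invariant.

The surjection $1-\theta\colon\bar{\g h}\to\g q_*\cap\g p$ is bijective by dimension. Thus, if $Y\in\g h$ and $(1-\theta)Y\in\g z$, then $\bar Y=0$. The last claim follows from \eqref{polar}, because $\g q\cap\g z\cap\g p=(\g z\cap\g p)\ominus\g b$.
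\end{proof}

Apply Lemma \ref{transitive} to $\g h\cap\g z$ inside the subalgebra $\g z\ominus\g b$. This yields a subspace $\g c$ such that
\[
\g a=\g b\oplus\g c
\]
is maximal abelian in $\g p$. We use this $\g a$ from now on. Let $\g r$ be the smallest graded subspace containing $\g h$, so that $\g r_\mu=\pr_{\g g_\mu}\g h$.

\begin{lemma}\label{torus}
\begin{enumerate}
\item For each $A\in\g c$ there is $T\in\g k_0$ with $A+T\in\g h$, and $[\g c,\g h]\subset\g h$. If a root $\beta$ vanishes on $\g b$, then $\g h$ contains $\g g_\beta$ or $\g g_{-\beta}$.
\item $[\g c,\g l]=0$. Hence $\g l$ and $\g q$ are graded, and $A_\lambda\in\g b$ for every root $\lambda$ with $\g l_\lambda\neq0$.
\item $\g r\subset\g q$, and $\g q_\mu=\g r_\mu+\theta\g r_{-\mu}$ for every root $\mu$.
\item If a root $\lambda$ vanishes on $\g c$, then
\begin{equation}\label{split}
\g h=(\g h\cap\g z_\lambda)+\bigl(\g h\cap(\g g_0+\g v_\lambda)\bigr).
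\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{transitive} and (J).

By (1), $\g r$ is the sum of the projections $\g r[\eta]$ of $\g h$ to the $\g b$-weight spaces $\g g[\eta]$. Since $\g q$ is $\g b$-invariant, $\g r\subset\g q$. For $\eta\neq0$, taking $\eta$-components in \eqref{polar} gives $\g q[\eta]=\g r[\eta]+\theta\g r[-\eta]$. So $\g q[\eta]$ is $\g c$-invariant, and so is its orthogonal complement $\g l[\eta]$ in $\g g[\eta]$. As $\g c\subset\g q$, we obtain $[\g c,\g l[\eta]]\subset\g l\cap\g q=0$. These spaces and $\g b$ generate $\g l$, which proves (2). Taking $\g a$-weight components in \eqref{polar} now gives (3).

For (4), the sum of the $\g q_\mu$ over the roots $\mu\in\R\lambda$ is a joint eigenspace in $\g q_*$ of $\ad\g c$ and the $D_X$. So the component $U$ of any $Y\in\g h$ in this sum lies in $\bar{\g h}$. Lift $U$ to $\g h$ and take the part of $\g c$-weight zero. This gives $Y'\in\g h\cap(U+\g g_0)$, and $Y-Y'\in\g g_0+\g v_\lambda$.
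\end{proof}

\section{The roots of the section}

\begin{proposition}\label{root}
Let $\lambda$ be a root with $\g l_\lambda\neq0$, and put $\g r'=\g r\cap\g v_\lambda$. Then:
\begin{enumerate}
\item the subalgebra generated by $\g h\cap\g z_\lambda$ and the $\g l_\mu$, $0\neq\mu\in\R\lambda$, contains $\g g^\lambda$;
\item $[\g g^\lambda,\g r']\subset\g r'\cap\g r^\perp$;
\item $\g g^\lambda\subset\g l$ or $[\g g^\lambda,\g l\cap\g v_\lambda]=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Throughout, $\sigma$ denotes a subalgebra $\operatorname{span}(Z,\theta Z,A_\lambda)\cong\g{sl}_2(\R)$, where $Z\neq0$ is a root vector of $\g l$ whose root lies in $\R\lambda$. Note that $\g a$ normalizes $\sigma$.

(1) Call the generated subalgebra $\g e$. By \eqref{polar} and \eqref{split}, its projection to $\g g^\lambda$ satisfies the hypothesis of Lemma \ref{transitive}. This projection contains $\sigma$, so it lies in no minimal parabolic subalgebra, and therefore equals $\g g^\lambda$. Thus $\g e\cap\g g^\lambda$ is a nonzero ideal of the simple algebra $\g g^\lambda$.

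(2) \emph{Step 1.} Fix $\sigma$. Put $W=[\sigma,\g q\cap\g v_\lambda]$, which is graded and $\theta$-stable, and put $\g u=\pr_W\g h$. We claim that $\g u$ is graded and that
\begin{equation}\label{u}
\g u\perp\g r,\qquad[\sigma,\g r']\subset\g u,\qquad\g u\cap\g q_*\subset\bar{\g h}.
\end{equation}

Let $Y,Y'\in\g h\cap(\g g_0+\g v_\lambda)$ and $Z'\in\sigma$. Since $[\g g_0,\g g_0]\subset\g k_0\perp\sigma$ and $\g z_\lambda\perp\g v_\lambda$,
\[
0=B(Z',[Y,Y'])=B([Z',\pr_WY],\pr_WY').
\]
By \eqref{split}, this says that $[\sigma,\g u]\perp\g u$. With \eqref{half} we get
\[
\dim[\sigma,\g u]\leq\dim W-\dim\g u\leq\dim\g u .
\]
By Lemma \ref{expansion}, $\g u$ is $\sigma$-invariant. So $\g u=[\sigma,\g u]$ is isotropic, and hence $\g u\perp\g h$.

The subspace $[A_\lambda,\g u]$ is the projection of $\bar{\g h}$ to the sum of the $\g g_\mu\subset\g v_\lambda$ with $\mu(A_\lambda)\neq0$. It is therefore invariant under $\g c$ and all $D_X$, as well as under $\ad A_\lambda$. On it we have $\ad X=D_XD_{A_\lambda}^{-1}\ad A_\lambda$ for $X\in\g b$, so it is graded. It generates $\g u$ as a $\sigma$-module, so $\g u$ is graded too.

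Consequently $\g u\perp\g r$ and $\pr_W\g r=\g u$, whence $[\sigma,\g r']\subset\g u$. Finally, $\g u\cap\g q_*$ is $\omega_{X_0}$-orthogonal to the Lagrangian subspace $\bar{\g h}$, so it lies in $\bar{\g h}$. This proves \eqref{u}.

\emph{Step 2.} A \emph{string} $S$ is the set of all roots with a given nonzero restriction to $\ker\lambda$. Put $\g g_S=\bigoplus_{\mu\in S}\g g_\mu$ and $E_S=\pr_{\g g_S}\g h\subset\g r'$. We show that $E_S$ is $\g g^\lambda$-invariant. It is invariant under $\g h\cap\g z_\lambda$, and $[\sigma,E_S]\subset\g u\cap\g g_S$. By (1), it suffices to prove $\g u\cap\g g_S\subset E_S$ for each $\sigma$. At most one root in $S$ vanishes on $\g b$, so Lemma \ref{torus}(1) leaves three cases.

(i) No root in $S$ vanishes on $\g b$. Then $\g u\cap\g g_S\subset\bar{\g h}\cap\g g_S\subset E_S$.

(ii) Some $\beta\in S$ vanishes on $\g b$, and $\g g_\beta\subset\g h$. Then $\g u\cap\g g_S\subset(\bar{\g h}\cap\g g_S)+\g g_\beta\subset E_S$, so $E_S$ is invariant. In fact $E_S=\g g_S$. To see this, note that $\langle\beta,\lambda\rangle=0$. For $\mu\in S\setminus\{\beta\}$ we thus have $\langle\mu,\beta\rangle>0$, so $\mu-\beta\in\R\lambda$ is a root. Since $\langle\mu,\mu-\beta\rangle>0$, the representation theory of $\g{sl}_2$ gives $\g g_\mu=[\g g_{\mu-\beta},\g g_\beta]\subset E_S$.

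(iii) Some $\beta\in S$ vanishes on $\g b$, and $\g g_{-\beta}\subset\g h$. Then $E_{-S}=\g g_{-S}$ by (ii). As $\g u\perp\g h$, we get $\g u\cap\g g_S=0$.

\emph{Step 3.} Each $E_S$ is now $A_\lambda$-invariant, hence graded. So $\g r'=\bigoplus_SE_S$ is a $\g g^\lambda$-module. Its submodule $\g r'\cap(\g r')^\perp=\g r'\cap\g r^\perp$ contains $[A_\lambda,\g r']$, by \eqref{u}. Thus $A_\lambda$ acts trivially on the quotient, and so does the simple algebra $\g g^\lambda$. This proves (2).

(3) By (2), $\g q\cap\g v_\lambda=\g r'+\theta\g r'$ is $\g g^\lambda$-invariant. So is its complement $\g l\cap\g v_\lambda$. Hence $[\g g^\lambda\cap\g q,\g l\cap\g v_\lambda]\subset\g q\cap\g l=0$. If $\g g^\lambda\not\subset\g l$, then $\g g^\lambda\cap\g q\neq0$, and the claim follows by simplicity.
\end{proof}

\section{The splitting}\label{splitting}

Write $\g l=\g l^0\oplus\g l^1\oplus\dots\oplus\g l^k$, where $\g l^0\subset\g b$ is the centre and the other summands are noncompact simple ideals. For $i\geq1$ let $\g f^i$ be the subalgebra generated by the $\g g^\lambda$, with $\lambda$ a root of $\g l^i$.

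If all these $\g g^\lambda$ lie in $\g l$, then $\g f^i=\g l^i$. Otherwise some $\g g^\lambda\not\subset\g l$. By Proposition \ref{root}(3), every root of $\g l$ is then proportional or orthogonal to $\lambda$. The root system of $\g l^i$ is irreducible, so it has rank one, and $\g l^i\subset\g f^i=\g g^\lambda$.

In both cases $\g f^i$ is simple and $\theta$-stable, and $\g a\cap\g f^i=\g b\cap\g l^i$. It is the sum of $\g f^i\cap\g g_0$ and some full root spaces, and it is normalized by $\g g_0$ and by $\g l$.

The next statement plays the role of the normalization step in \cite{BD}.

\begin{proposition}\label{normalize}
For each $i\geq1$ there is a subalgebra $\g d\supset\g h+\g l+\g a$ such that $\g d\cap\theta\g d$ normalizes $\g f^i$.
\end{proposition}

\begin{proof}
Write $\g f=\g f^i$. Let $\g m=\g f\oplus Z_{\g g}(\g f)$ be its normalizer, and let $W=\g m^\perp$. Then $W$ is a graded $\theta$-stable $\g m$-module without $\g f$-fixed vectors. Since $\g g_0+\g l\subset\g m$, it lies in $\g q$ and has no zero weight.

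Let $\g r'$ be the sum of the $\g r_\mu$ over the roots $\mu$ that are not roots of $\g f$. In both cases above, $\g r'=\g r\cap\g v_\lambda$ for each root $\lambda$ of $\g l^i$. By Proposition \ref{root}(2), $\g r'$ is an $\g f$-module, and
\[
W_+:=[\g f,\g r']=\pr_W\g r=\g r\cap W\quad\text{satisfies}\quad W_+\perp\g r .
\]
By \eqref{half}, $W_+$ is maximal isotropic in $W$, of half the dimension, and equals $\pr_W\g h$.

Call a root \emph{active} if it is not a root of $\g f$ and does not vanish on $\g a\cap\g f$. For active $\nu$ we have $\g g_{\pm\nu}\subset W$. The spaces $\g r_\nu$ with $\nu$ active generate $W_+$ as an $\g f$-module.

Write each element of $\g h$ as $Y=T+U$, with $T\in\g m$ and $U\in W_+$. For $Y,Y',Y''\in\g h$ we have
\[
0=B([Y,Y'],U'')=B\bigl([T,U']-[T',U]+[U,U'],\,U''\bigr).
\]
So the trilinear form $B([T+\frac12U,U'],U'')$ on $\g h$ is symmetric in $Y,Y'$. It is skew in $Y',Y''$. By (S),
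\begin{equation}\label{koszul}
B\bigl(T+\tfrac12U,[U',U'']\bigr)=0\qquad(T+U\in\g h,\ \ U',U''\in W_+).
\end{equation}

We claim that $B(U,[W_+,W_+])=0$ for all $U\in W_+$. The vectors $U$ with this property form an $\g f$-submodule, so we may assume $U\in\g r_\nu$ with $\nu$ active. It suffices to consider weight vectors $U',U''$ whose weights add up to $-\nu$. Then $[U',U'']\in\g g_{-\nu}\subset W$ is orthogonal to $T$, and \eqref{koszul} gives the claim.

Now \eqref{koszul} reads $[T,W_+]\perp W_+$, so $[T,W_+]\subset W_+$. Let $\g m_+$ be the normalizer of $W_+$ in $\g m$, and put
\[
\g d=\g m_+\oplus W_+=\g m_++\g h .
\]
This is a subalgebra, because $\g m_+$ normalizes it and $[\g h,\g h]\subset\g h$. Since $W_+$ is isotropic, $W_+\cap\theta W_+=0$, so $\g d\cap\theta\g d\subset\g m$.

Clearly $\g a+\g f\subset\g m_+$. Let $\mu$ be a root of $\g l^j$ with $j\neq i$. Then $\g l_\mu$ centralizes $\g f$, and $\mu$ vanishes on $\g a\cap\g f$. So an active root $\nu$ is not proportional to $\mu$, and Proposition \ref{root}(2) gives $[\g l_\mu,\g r_\nu]\subset\g r\cap W=W_+$. Hence $\g l_\mu\subset\g m_+$, and $\g l\subset\g d$.
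\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\g e$ be the subalgebra generated by $\g h$, $\g l$ and $\g a$. Since $\g e+\g k=\g g$, Lemma \ref{transitive} gives a parabolic subalgebra with
\begin{equation}\label{parabolic}
\g g^\Theta+\g n_\Theta\subset\g e\subset\g z_\Theta+\g n_\Theta .
\end{equation}
Here $\g g^\Theta\subset\g e\cap\theta\g e\subset\g z_\Theta$. In particular $\g a+\g l\subset\g z_\Theta$, so this parabolic subalgebra is standard for our $\g a$ and a suitable $\Lambda$.

By Proposition \ref{root}(1), $\g f^i\subset\g e\cap\theta\g e$, and hence $\g f^i\subset\g g^\Theta$. By Proposition \ref{normalize}, $\g g^\Theta$ normalizes $\g f^i$. So the $\g f^i$ are simple ideals of $\g z_\Theta$. They are distinct because $\g a\cap\g f^i=\g b\cap\g l^i$. Let $\g f^0$ be the orthogonal complement of their sum in $\g z_\Theta$. It is an ideal containing $\g l^0$.

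For $0\leq i\leq k$ let $\g h^i$ be the image of $\g h$ under the homomorphism $\g z_\Theta+\g n_\Theta\to\g f^i$. If $Y\in\g h$ has image $Y^i$, then $B(Y^i,\g l)=B(Y,\g l^i)=0$. Also $\g n_\Theta\perp\g z_\Theta$. Hence
\[
\g h\subset\g h^0\oplus\dots\oplus\g h^k\oplus\g n_\Theta\subset\g q .
\]
By Lemma \ref{orbits}, the middle algebra has the same orbits as $\g h$.

Let $M_i$ and $\Sigma_i$ be the orbits of $\g f^i$ and $\g l^i$ through $o$. Under $M\cong N_\Theta\times\prod M_i$, each $H$-orbit is the product of $N_\Theta$ and orbits of the $\g h^i$. So the orbits of $\g h^i$ are closed, and the closure $H_i$ of its connected group has the same orbits. These orbits all meet $\Sigma_i$, and they do so orthogonally. The section $\Sigma_0$ is flat. If $i\geq1$ and $\g f^i=\g l^i$, then $\g h^i=0$. For the other $i\geq 1$, $M_i$ has rank one, and $\Sigma_i$ is real hyperbolic by Proposition \ref{realsection} below.

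For the converse, a section in $F_\Theta$ meets every extended orbit. It does so orthogonally because $\g n_\Theta\perp\g z_\Theta$.
\end{proof}

\section{Rank one}

In this section $M$ has rank one and $\g n=\g g_\alpha\oplus\g g_{2\alpha}$. Proposition \ref{rankone} and the constancy of the curvature of proper sections are known; see \cite{Wu,BD,DL2}. We include short uniform proofs.

For $0\neq Z\in\g g_{2\alpha}$ put $J_ZU=[Z,\theta U]$. By $\g{sl}_2$-theory, $J_Z$ is a bijection of $\g g_\alpha$. Moreover,
\begin{equation}\label{JZ}
\langle J_ZU,U'\rangle=\langle Z,[U,U']\rangle .
\end{equation}

\begin{lemma}\label{examples}
Let $\g w\subset\g g_\alpha$ be abelian, and let $V=0$ or $V=\g a$. Then $\g a\oplus(1-\theta)\g w$ is tangent to a totally geodesic submanifold of constant curvature $-|\alpha|^2$. The group of $V\oplus(\g n\ominus\g w)$ acts polarly, with a section tangent to $(\g a\ominus V)\oplus(1-\theta)\g w$.
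\end{lemma}

\begin{proof}
For $E,E',E''\in\g w$, the bracket $[[\theta E,E'],E'']$ is symmetric in $E',E''$. Also $[\theta E,E']+[\theta E',E]=2\langle E,E'\rangle A_\alpha$. By (S), these two properties force
\[
[[\theta E,E'],E'']=|\alpha|^2\bigl(\langle E,E'\rangle E''+\langle E,E''\rangle E'-\langle E',E''\rangle E\bigr).
\]
So $\theta\g w+(\g a+[\theta\g w,\g w])+\g w$ is a $\theta$-stable subalgebra with no roots other than $\pm\alpha$. This proves the first claim.

It follows that $\g s=(\g a\ominus V)\oplus(1-\theta)\g w$ is a Lie triple system. Both $\g s$ and $[\g s,\g s]\subset\g k_0+(1+\theta)\g w$ are orthogonal to $V\oplus(\g n\ominus\g w)$. Finally, $\g s$ is the normal space of a closed orbit, so $\exp(\g s)\cdot o$ meets all orbits.
\end{proof}

\begin{proposition}\label{realsection}
Let $H$ act polarly with section $\Sigma\neq M$, and let $\g a\subset\g s$. Then $\g l_{2\alpha}=0$. Hence $\g s=\g a\oplus(1-\theta)\g w$, where $\g w=\g l_\alpha$ is abelian.
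\end{proposition}

\begin{proof}
We may assume $\dim\Sigma\geq2$. Then $L$ is transitive on the unit tangent bundle of $\Sigma$, so it suffices to treat one line $\g a\subset\g s$.

All $H$-orbits have the same accumulation set in $M(\infty)$. We first show that its open complement $\Omega$ is nonempty. This is clear if $H$ preserves a proper totally geodesic submanifold, possibly a point. That is the case if $H$ is semisimple, because it then has a totally geodesic orbit (Karpelevich--Mostow \cite{Mo1}). It is also the case if the radical of $H$ is nontrivial and has fixed points in $M$.

Otherwise the radical has no fixed point in $M$. By (M) it fixes a point at infinity. It fixes at most two, since three would determine a fixed point in $M$. So $H$ fixes some $x\in M(\infty)$, and $\g h\subset\g k_0'+\g a'+\g n'$ for an Iwasawa decomposition belonging to $x$. If $\g h\subset\g k_0'+\g n'$, the orbits lie in horospheres, and $\Omega\neq\emptyset$. If not, then after conjugation by $\exp\g n'$ the algebra $\g h$ contains an element $A+T$ with $0\neq A\in\g a'$ and $T\in\g k_0'$. By (J), $\g h$ is $\g a'$-invariant. One orbit is then $N_1\cdot\gamma$, where $\gamma$ is a geodesic with endpoints $x,x'$ and $N_1=\exp(\g h\cap\g n')\neq\exp\g n'$. This orbit accumulates only in $\{x\}\cup N_1x'\neq M(\infty)$.

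For $\xi\in\Omega$, the horoballs centred at $\xi$ meet $H\cdot o$ in compact sets. So the Busemann function of $\xi$ attains a minimum on $H\cdot o$, and a normal geodesic of this orbit ends at $\xi$. Thus the image of $H\times\Sigma(\infty)\to M(\infty)$ contains $\Omega$. By Sard's theorem there is $\xi\in\Sigma(\infty)$ whose stabilizer, together with $\g h$ and $\g l$, spans $\g g$.

Choose $\g a\subset\g s$ and the ordering so that this stabilizer is $\g g_0+\theta\g n$. Then $\pr_{\g n}\g h=\g q\cap\g n$. So any $U,U'\in\g q_\alpha$ are the $\g n$-components of two elements of $\g h$. The $\g g_{2\alpha}$-component of their bracket is $[U,U']$, which therefore lies in $\g q$.

Suppose $0\neq Z\in\g l_{2\alpha}$. Then $J_Z\g q_\alpha\subset\g q_\alpha$, and \eqref{JZ} with $U'=J_ZU$ gives $\g q_\alpha=0$. Hence $\g l\supset\g g_{\pm\alpha}$ and $\g l=\g g$, a contradiction.
\end{proof}

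\begin{proposition}\label{rankone}
Let $H$ be solvable and act polarly, with $\Sigma\neq M$ and all orbits of the same dimension. Then $H$ has the same orbits as a conjugate of a group in Lemma \ref{examples}.
\end{proposition}

\begin{proof}
By (M), $H$ fixes a point $x\in M(\infty)$. Any point of $\Sigma$ can serve as $o$ in \eqref{polar}. In this proof $\g a$ is the line at $o$ pointing to $x$, so that $\g h\subset\g k_0+\g a+\g n$. We use that nested connected groups whose orbits have equal dimensions have the same orbits.

\emph{Case 1: $x\notin\Sigma(\infty)$.} Let $o$ minimize the Busemann function of $x$ on $\Sigma$. Then $\g a\subset\g q$. By \eqref{polar} and (J), $\g h$ is graded. By Lemma \ref{orbits}, $\g h$ has the same orbits as $\g h+\g a$, and hence as $\g a+(\g h\cap\g n)$.

Put $\g w_j=\g g_{j\alpha}\ominus\g h_{j\alpha}$, so that $\g s=(1-\theta)(\g w_1+\g w_2)$. For $E,E'\in\g w_1+\g w_2$, the vector
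\[
[(1-\theta)E,(1-\theta)E']=(1+\theta)\bigl([E,E']-[\theta E,E']\bigr)
\]
lies in $\g l$ and so is orthogonal to $\g h$. This gives $[\g w_1,\g w_1]\subset\g w_2$. If $0\neq Z\in\g w_2$, it also gives $(1+\theta)J_Z\g w_1\subset\g l$ and $J_Z\g w_1\subset\g w_1$. By \eqref{JZ}, $J_Z\g h_\alpha\subset\g w_1$ as well. Then $\g w_1=\g g_\alpha$ and $(1\pm\theta)\g g_\alpha\subset\g l$, so $\g l=\g g$, which is excluded. Hence $\g w_2=0$ and $\g w_1$ is abelian.

\emph{Case 2: $x\in\Sigma(\infty)$.} We follow \cite{BD}. By Proposition \ref{realsection}, $\g w=\g l_\alpha$ is abelian, and $\g h\subset\g k_0+(\g n\ominus\g w)$ projects onto $\g n\ominus\g w$. Write elements of $\g h$ as $T+U+Z\in\g k_0+\g q_\alpha+\g g_{2\alpha}$, and fix $E\in\g w$. Since $T\in\g q$, we have $[T,E]\in\g q_\alpha$. From $\langle[\g h,\g h],E\rangle=0$ we get $\langle[T,E],U'\rangle=\langle[T',E],U\rangle$. So $F(U)=[T,E]$ is a well-defined symmetric endomorphism of $\g q_\alpha$.

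Suppose that $F$ has an eigenvalue $\kappa\neq0$. The algebra $\Ad(\exp(E/\kappa))\g h$ still lies in $\g q\cap(\g g_0+\g n)$. Its projection to $\g g_\alpha$ is $(1-F/\kappa)\g q_\alpha\neq\g q_\alpha$. So its orbit through $o$ has smaller dimension, a contradiction.

Hence $\g t=\pr_{\g k_0}\g h$ centralizes $\g w$. By Lemma \ref{orbits}, $\g h$ has the same orbits as the subalgebra $\g t+(\g n\ominus\g w)$, and so as $\g n\ominus\g w$.
\end{proof}

\section{Proofs of Theorems \ref{B} and \ref{C}}

\subsection*{The examples}
Given an admissible datum, put $\Theta=\Psi\cup\Phi$. Then $\g g^\Theta=\g g^\Psi\oplus\bigoplus_{\alpha\in\Phi}\g g^\alpha$, and
\[
V\oplus(\g n_\Psi\ominus\g w)=(V\cap\g a_\Theta)\oplus\bigoplus_{\alpha\in\Phi}\Bigl((V\cap\R A_\alpha)\oplus(\g g_\alpha\ominus\g w_\alpha)\oplus\g g_{2\alpha}\Bigr)\oplus\g n_\Theta .
\]
This is the canonical extension of a product of Euclidean translations, the trivial action on $B_\Psi$, and actions from Lemma \ref{examples}. So it is polar, with the section given in Theorem \ref{C}. The group is closed and acts freely, because it is a connected subgroup of the Iwasawa group $\exp(\g a+\g n)$.

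\subsection*{Proof of Theorem \ref{C}}
Given a polar action, use the notation of Section \ref{splitting}. Each $\g f^i$, $i\geq1$, corresponds to a connected component of $\Theta$ in the Dynkin diagram. Let $\Psi$ be the union of the components with $\g f^i=\g l^i$. Each remaining $\g f^i$ equals $\g g^\alpha$ for a root $\alpha$ isolated in $\Theta$. Let $\Phi$ be the set of these roots.

By Proposition \ref{realsection}, for such an $i$ we have $\g l^i\cap\g p=\R A_\alpha\oplus(1-\theta)\g w_\alpha$ with $\g w_\alpha\neq0$ abelian. Since $\g l^0\subset\g a_{\Psi\cup\Phi}$, the space $\g s$ has the stated form with $V=\g a_{\Psi\cup\Phi}\ominus\g l^0$. Lemma \ref{examples} gives the isometry type, and the examples give the converse. \qed

\subsection*{Proof of Theorem \ref{B}}
Every homogeneous foliation of a Hadamard manifold is the orbit foliation of a closed connected solvable group \cite[Proposition 2.2]{BDT}. So let $H$ be solvable and polar, with all orbits of the same dimension. We use the notation of Sections \ref{grading}--\ref{splitting}. Now \eqref{polar} holds at every point of $\Sigma$.

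\emph{Step 1: \eqref{split} holds for every root $\lambda$, and $\g r\cap\g v_\lambda$ is invariant under $\g h\cap\g z_\lambda$.}
For a nonzero weight $\nu$ of $\g c$, let $\g g(\nu)\subset\g q$ and $\g h(\nu)$ be the weight spaces. By \eqref{polar}, $\g h(\nu)+\theta\g h(-\nu)=\g g(\nu)$. By Lemma \ref{torus}(1), $\g h(\nu)\subset[\g h,\g h]$. By Lie's theorem, $[\g h,\g h]\perp\g h$. Counting dimensions gives
\[
\g h(\nu)=\g g(\nu)\cap\g h(-\nu)^\perp .
\]
Since $B([\g b,\g h],\g h)=0$, the space $\g h(\nu)$ is $\g b$-invariant. Thus $\g r_\lambda\subset\g h$ whenever $\lambda|_{\g c}\neq0$. Together with Lemma \ref{torus}(4), this proves \eqref{split} for all roots.

Distinct roots in a string $S$ are not proportional. So \eqref{split} gives $\pr_{\g g_S}\g h=\bigoplus_{\mu\in S}\g r_\mu$, and the second claim follows.

\emph{Step 2: mobile roots.}
Let $\g f$ be a simple ideal of $\g g^\Theta$ contained in $\g f^0$. Its root spaces lie in $\g q$. We will show that $\g f$ has real rank one and that $\g a\cap\g f\subset\g b$.

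Call a root $\lambda$ of $\g f$ \emph{mobile} if $\g r_{s\lambda}\neq0\neq\g r_{t\lambda}$ for some $s>0>t$. If $\lambda$ is not mobile, Lemma \ref{torus}(3) shows that $\g r_{t\lambda}=\g g_{t\lambda}$ for all $t$ of one sign, and $\g r_{t\lambda}=0$ for all $t$ of the other sign.

Let $\lambda$ be mobile, and let $\g e^\lambda$ be the graded subalgebra generated by $\g a$ and $\g h\cap\g z_\lambda$. By \eqref{split}, its projection to $\g g^\lambda$ satisfies the hypothesis of Lemma \ref{transitive}. It lies in neither of the two minimal parabolic subalgebras containing $A_\lambda$. Hence $\g e^\lambda\supset\g g^\lambda$, and by Step 1, $\g r\cap\g v_\lambda$ is a $\g g^\lambda$-module. Also $A_\lambda\in\g b$. Otherwise $\g h\cap\g z_\lambda$ would be graded, and $\g e^\lambda$ would be solvable.

\emph{Step 3: nonproportional mobile roots $\lambda,\mu$ are orthogonal.}
The algebra $\g h\cap\g z_\lambda$ acts, through its projection to $\g g^\lambda$, on the rank one space $M_\lambda$ of $\g g^\lambda$. Let $\gamma_\lambda=\exp(\R A_\lambda)\cdot o\subset\Sigma$. By \eqref{split} and \eqref{polar}, applied along $\gamma_\lambda$, the orbit through each point of $\gamma_\lambda$ is a hypersurface of $M_\lambda$ orthogonal to $\gamma_\lambda$. There is no fixed point in $M_\lambda$, since $\gamma_\lambda$ would be normal to a sphere about it and would pass through it. By (M) there is a fixed point $x_\lambda\in M_\lambda(\infty)$. It is not an endpoint of $\gamma_\lambda$, because $\lambda$ is mobile.

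We may replace $o$ by $\exp(X)\cdot o$ with $X\in\g b$. This does not change $\g a$, $\g b$, $\g c$, $\g l$ or the root spaces. The projection of the new point to $M_\lambda$ lies on $\gamma_\lambda$ and depends only on $\lambda(X)$. Since $\lambda$ and $\mu$ are independent on $\g b$, we can arrange that it is the foot of the perpendicular from $x_\lambda$ to $\gamma_\lambda$, and likewise for $\mu$. We use this base point in the present step only.

The unit vector $\xi_\lambda\in\g g^\lambda\cap\g p$ pointing to $x_\lambda$ is now orthogonal to $\g a$. By \eqref{polar}, \eqref{split} and Lemma \ref{torus}(1), there is $T\in\g k\cap\g z_\lambda$ with $\xi_\lambda+T\in\g h$. The flow of $T$ fixes $o$ and $x_\lambda$, so $[T,\xi_\lambda]=0$. The same holds for $\mu$.

By (J) and Lie's theorem, $\ad\xi_\lambda$ and $\ad\xi_\mu$ are simultaneously triangular over $\mathbb C$. So $\ad[\xi_\lambda,\xi_\mu]$ is nilpotent. It is also skew-symmetric, and hence $[\xi_\lambda,\xi_\mu]=0$. As $\lambda$ and $\mu$ are independent, every root component of $\xi_\lambda$ commutes with every root component of $\xi_\mu$. The components of $\xi_\lambda$ come in pairs $U,-\theta U$, and $[\theta U,U]$ is a nonzero multiple of $A_\lambda$ when $U\neq0$. Therefore $\mu(A_\lambda)=0$.

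\emph{Step 4: for such $\lambda,\mu$ we have $[\g g^\lambda,\g g^\mu]=0$.}
Suppose $[\g g^\lambda,\g r_{\mu'}]\neq0$ for a root $\mu'\in\R\mu$. Then the $\g g^\lambda$-module $\g r\cap\g v_\lambda$ has weights $\mu'\pm t\lambda$ for some $t\neq0$. Reflecting $\mu'-t\lambda$ in the $\g g^\mu$-module $\g r\cap\g v_\mu$ gives $\g r_{-\mu'-t\lambda}\neq0$. So $\mu'+t\lambda$ is mobile. It is neither proportional nor orthogonal to $\lambda$, contrary to Step 3.

Thus the subalgebra $\g g_0+Z_{\g g}(\g g^\lambda)$ contains $\g a$ and $\g h\cap\g z_\mu$. It therefore contains $\g g^\mu$, whose root spaces must then centralize $\g g^\lambda$.

\emph{Step 5: $\g f$ has real rank one.}
For a root $\lambda$ of $\g f$, put $\g d_\lambda=\g g_\lambda$ if $\lambda$ is mobile, and $\g d_\lambda=\g r_\lambda$ otherwise. In both cases $\g d_\lambda$ lies in the algebra generated by $\g a$ and $\g h\cap\g z_\lambda$, so it preserves $\g r\cap\g v_\lambda$.

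The space $\g d=\g g_0\oplus\bigoplus_\lambda\g d_\lambda$ is a subalgebra. Indeed, $[\g d_\lambda,\g d_\mu]\subset\g d$ is clear for proportional roots. For nonproportional roots the bracket vanishes if both are mobile, and lies in $\g r_{\lambda+\mu}\subset\g d$ otherwise.

The homomorphism $\g z_\Theta+\g n_\Theta\to\g f$ maps $\g h$, $\g l$ and $\g a$ into $\g d$. By \eqref{parabolic}, their images generate $\g f$, so $\g f\subset\g d$. Hence all roots of $\g f$ are mobile. By Steps 2 and 3 and the irreducibility of its root system, $\g f$ has real rank one and $\g a\cap\g f\subset\g b$.

\emph{Step 6: conclusion.}
Every simple ideal of $\g g^\Theta$ is now contained in $\g l$ or has real rank one, and $\g a\cap\g g^\Theta\subset\g b$. Let $\Psi\subset\Theta$ consist of the simple roots of the ideals contained in $\g l$. Each $\alpha\in\Theta\setminus\Psi$ is isolated in $\Theta$. Moreover $\g c\subset\g a_\Theta$, and
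\[
\g l=(\g a_\Theta\ominus\g c)\oplus\g g^\Psi\oplus\bigoplus_{\alpha\in\Theta\setminus\Psi}(\g l\cap\g g^\alpha).
\]
Write $\g z_\Theta=\g k'\oplus\g a_\Theta\oplus\g g^\Theta$, where the ideal $\g k'\subset\g k_0$ acts trivially on $F_\Theta$. Let $\g h^\alpha$ be the projection of $\g h$ to $\g g^\alpha$. As in the proof of Theorem \ref{A},
\[
\g h\subset\g k'\oplus\g c\oplus\bigoplus_{\alpha\in\Theta\setminus\Psi}\g h^\alpha\oplus\g n_\Theta\subset\g q .
\]
By Lemma \ref{orbits}, the middle algebra has the same orbits as $\g h$. Omitting $\g k'$ does not change them.

Each $\g h^\alpha$ is solvable and induces a homogeneous polar foliation of $M_\alpha$ with closed leaves and a proper section. Apply Proposition \ref{rankone}. After conjugation in the group of $\g g^\alpha$, which normalizes $\g n_\Theta$ and centralizes the other summands, we may replace $\g h^\alpha$ by
\[
V_\alpha\oplus(\g g_\alpha\ominus\g w_\alpha)\oplus\g g_{2\alpha},
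\]
where $V_\alpha\subset\R A_\alpha$ and $\g w_\alpha$ is abelian. Put $\Phi=\{\alpha:\g w_\alpha\neq0\}$, $\g w=\bigoplus\g w_\alpha$ and $V=\g c\oplus\bigoplus V_\alpha$. This datum is admissible, and the resulting algebra is $V\oplus(\g n_\Psi\ominus\g w)$. \qed

\end{document}
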